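\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bQ}{\overline{\Q}}
\newcommand{\bZ}{\overline{\Z}}
\newcommand{\bQp}{\overline{\Q}_p}
\newcommand{\e}{\varepsilon}
\newcommand{\lra}{\longrightarrow}
\newcommand{\tr}{{\rm tr}}
\newcommand{\Frob}{{\rm Frob}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Frac}{{\rm Frac}}

\title[Hecke fields in $p$-adic families]
{Growth of Hecke fields in $p$-adic families of\\ automorphic forms of arbitrary rank}
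\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\I$ be a residually irreducible Hida family on a definite unitary group of rank $n$.
Fix the weight and let the character at $p$ vary. We prove that the Hecke fields of the members of $\I$
have bounded degree over $\Q(\mu_{p^\infty})$ on a Zariski dense set if and only if the Galois
representation of $\I$ is induced from a character. This extends Hida's horizontal theorem from $GL_2$ to every rank.
We deduce it from a rigidity theorem for $p$-adic families of Galois representations of any dimension over any number field.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{introduction}

Let $p$ be a prime and let $\mu=\mu_{p^\infty}$ be the group of roots of unity of $p$-power order.
An ordinary $p$-adic family of automorphic forms has infinitely many members of each classical weight,
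with characters of growing conductor at $p$. The values of these characters already force the Hecke fields to grow.
One expects the Hecke fields to grow even over $\Q(\mu)$, unless the family is built from Hecke characters.

In \cite{hida1}, Hida proved this for elliptic modular forms. His horizontal theorem says that the Hecke fields of the members
of a fixed weight generate a finite extension of $\Q(\mu)$ exactly when the family has complex multiplication.
He treated Hilbert modular families, and the unboundedness of the individual degrees, in \cite{hida2}.
Stubley \cite{stubley} applied these ideas to forms of weight one. In higher rank, Shin and Templier \cite{ST} showed that
fields of rationality for classical groups grow with the level. They measure degrees over $\Q$, so their results do not
exclude that all of the growth in a $p$-adic family comes from $\mu$. To our knowledge the problem over $\Q(\mu)$ has remained open beyond $GL_2$.

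In this paper we solve it in arbitrary rank. Fix an embedding $\bQ\subset\bQp$. Let $\cO$ be the ring of integers of a finite extension of $\Q_p$,
let $W\simeq\Z_p^r$ with $r\ge1$, and put $\Lambda=\cO[[W]]$. Let $\I\supset\Lambda$ be an integral domain which is finite over $\Lambda$,
and let $\Omega$ be an algebraic closure of $\Frac\,\I$. An element of $\Omega$ is called \emph{constant} if it is algebraic over $\Q_p$.
Let $K$ be a number field and $S$ a finite set of places of $K$ containing those above $p$ and $\infty$. By a \emph{family} we mean a semisimple representation
$$\rho:G_K=\Gal(\bQ/K)\lra GL_n(\Omega),$$
unramified outside $S$, such that the coefficients of $\det(X-\rho(g))$ are continuous functions $G_K\lra\I$.

A \emph{point} of $\I$ is a continuous $\cO$-algebra homomorphism $x:\I\lra\bQp$. It restricts to a character $\kappa_x$ of $W$.
For $v\notin S$ we define the Hecke polynomial
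$$H_{v,x}(X):=x\big(\det(X-\rho(\Frob_v))\big),$$
and the Hecke field $\Q(x)$ is generated by the coefficients of all $H_{v,x}$.
For a continuous character $\lambda:W\lra\bQp^\times$, let $X_\lambda(\I)$ be the set of points $x$ such that $\kappa_x/\lambda$ has finite order.
We call $\lambda$ an \emph{arithmetic weight} if the following hold:
\begin{enumerate}
\item[(Rat)] $\Q(x)\subset\bQ$ for all $x\in X_\lambda(\I)$;
\item[(Int)] for each $v\notin S$, of residue characteristic $\ell$, there is an integer $h$ such that the coefficients of $\ell^hH_{v,x}$
are algebraic integers for all $x\in X_\lambda(\I)$;
\item[(Pur)] there is an integer $w_\lambda$ such that every complex absolute value of every root of $H_{v,x}$ equals $(Nv)^{w_\lambda/2}$,
for all $v\notin S$ and $x\in X_\lambda(\I)$;
\item[(Gal)] for $x\in X_\lambda(\I)$ and $\sigma\in G_\Q$ there is a continuous representation $\rho_{x,\sigma}:G_K\lra GL_n(\bQp)$, unramified outside $S$,
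with Frobenius polynomials $\sigma(H_{v,x})$, and these representations have only finitely many semisimplified reductions.
\end{enumerate}
We say that $\rho$ is \emph{arithmetic at} $\lambda_0$ if there are continuous characters $\chi_1,\ldots,\chi_t$ of $W$ with $\bigcap_i\ker\chi_i=0$
such that $\lambda_0\chi_i^m$ is an arithmetic weight for all $i$ and all integers $m\ge0$.
For Hida families these properties follow from known theorems (Section \ref{unitary}). Our result is the following.

\begin{theorem}[Main Theorem]\label{main}
Let $\rho$ be a family which is arithmetic at $\lambda_0$. Suppose that $[\Q(x)(\mu):\Q(\mu)]$ is bounded on a subset of $X_{\lambda_0}(\I)$
which is Zariski dense in ${\rm Spec}\,\I$. Then there is a totally real or CM field $E$, finite and Galois over $\Q$, such that $\tr\,\rho(g)$ is constant
for every $g\in\Gal(\bQ/KE^{\rm ab})$. Moreover:
\begin{enumerate}[{\rm (a)}]
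\item If some $\rho(g)$ has eigenvalues $\alpha_1,\ldots,\alpha_n$ with $\alpha_i/\alpha_j$ non-constant for all $i\ne j$, then $\rho$ has abelian image on an open subgroup of $G_K$.
\item If the identity component of the Zariski closure of $\rho(G_K)$ acts irreducibly, then for every $g\in G_K$ all ratios of eigenvalues of $\rho(g)$ are constant.
\end{enumerate}
\end{theorem}

For unitary groups this gives an unconditional criterion. The setting is recalled in Section \ref{unitary}.

\begin{theorem}\label{main-unitary}
Let $\I$ be an irreducible component of the ordinary Hecke algebra of a definite unitary group of rank $n\ge2$ at a non-Eisenstein maximal ideal,
and let $\rho$ be its Galois representation. For every dominant weight $\lambda$ the following are equivalent:
\begin{enumerate}[{\rm (1)}]
\item $\rho$ is induced from a character;
\item the fields $\Q(x)$, $x\in X_\lambda(\I)$, generate a finite extension of $\Q(\mu)$;
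\item $[\Q(x)(\mu):\Q(\mu)]$ is bounded on a Zariski dense subset of $X_\lambda(\I)$.
\end{enumerate}
\end{theorem}

In particular, in a family which is not induced, the members of bounded degree over $\Q(\mu)$ form a proportion $O(p^{-m})$
of those whose character has order at most $p^m$ (Corollary \ref{count}).

\begin{remark}
Some hypothesis is needed in {\rm (a)}, as one sees from the tensor product of a CM family with the representation of a fixed non-CM newform.
If $r=1$, every infinite set of points is Zariski dense, so the degrees tend to infinity whenever the conclusion of Theorem \ref{main} fails.
If $r>1$ we make no claim about infinite sets which are not Zariski dense. We do not obtain a rate of growth.
\end{remark}

Hida's method combines the finiteness of a set of Weil numbers modulo roots of unity with the rigidity of the formal multiplicative group.
In our situation the roots of $H_{v,x}$ lie in varying extensions of $\Q(\mu)$, and such finiteness is not available. For instance, the roots of
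$X^2-(\zeta+\zeta^{-1})X+\ell$, $\zeta\in\mu$, fall into infinitely many classes modulo roots of unity.
We therefore work with traces, and we compare different weights. The proof has four steps:
\begin{enumerate}
\item each Hecke operator $a_v=\tr\,\rho(\Frob_v)$ is integral over the algebra of finite linear combinations of group elements $[s]$, $s\in W\otimes\Q_p$;
\item for every $s$ which occurs in the minimal polynomial of $a_v$, the numbers $\chi_i(s)$ are Weil numbers;
\item up to $\mu$, these Weil numbers lie in one number field $E$, independent of $v$;
\item if the prime below $v$ splits completely in a large ray class field of $E$, then all such $s$ are close to $0$, so that $a_v$ is nearly constant.
\end{enumerate}

Step (1) rests on Section \ref{cyclotomic}. As in the work of Deligne and Serre \cite{DS}, the starting point is that algebraic integers with bounded conjugates are scarce.
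Over $\Q(\mu)$ they are short sums of roots of unity, an observation which goes back to Cassels \cite{cassels} and Loxton \cite{loxton}.
Dvornicich and Zannier \cite{DZ} combined this with the theory of torsion points on tori to prove Hilbert irreducibility over cyclotomic fields,
and Stubley \cite{stubley} used it for Hida families. Proposition \ref{key} is a $p$-adic analytic form of their argument, based on a theorem of Monsky \cite{monsky}.
Steps (2), (3) and (4) are carried out in Sections \ref{minimal}, \ref{field} and \ref{proof}. Theorem \ref{main-unitary} is proved in Section \ref{unitary}.

\section{Preliminaries on weights and points}\label{prelim}

\subsection{Points and dense sets}
In proving Theorem \ref{main} we may assume that $\Frac\,\cO$ is algebraically closed in $\Frac\,\I$.
Indeed, the constants of $\Frac\,\I$ form a finite extension of $\Q_p$. Adjoin its ring of integers $\cO_1$ to $\I$, extend the points of the given dense set,
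pass to a dense subset on which they induce one and the same embedding of $\cO_1$, and replace $\cO$ by $\cO_1$.
Then $\bQp\otimes_\cO\I$ is a domain.

Write $W$ additively and put $V=W\otimes_{\Z_p}\Q_p$. The domain $\bigcup_{b\ge0}\bQp\otimes_\cO\cO[[p^{-b}W]]$ is integral over $\Lambda[1/p]$,
and we fix a $\Lambda$-embedding of it in $\Omega$. Thus $\bQp$ is the field of constants, and $\Omega$ contains elements $[s]$, $s\in V$,
which are linearly independent over $\bQp$ and satisfy $[s+s']=[s][s']$.

Let $R$ be the integral closure of $\Lambda[1/p]$ in $\Omega$. A \emph{point} of $R$ is a $\bQp$-algebra homomorphism $x:R\lra\bQp$ which is continuous on $\Lambda$.
It restricts to a point of $\I$. By integrality every point of $\I$, and every continuous character of $W$, comes from a point of $R$.
We write $a(x)$ for $x(a)$ and put $\kappa_x(s)=[s](x)$ for $s\in V$.

A set $Y$ of points of $R$ is \emph{dense} if no non-zero element of $R$ vanishes on $Y$. Every non-zero element of $R$ divides a non-zero element of $\Lambda$,
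so $Y$ is dense exactly when its restriction to $\I$ is Zariski dense. Since $R$ is a domain, a finite union of non-dense sets is not dense.

Let $\lambda$ be a continuous character of $W$, extended in some way to a homomorphism $V\lra\bQp^\times$.
Let $X_\lambda$ be the set of points of $R$ above $X_\lambda(\I)$. It is dense, because an element of $\bQp\otimes_\cO\Lambda$ is determined by its values at
the characters of finite order, and hence also by its values at their twists by $\lambda$. We put
$$[s]_\lambda:=\lambda(s)^{-1}[s],\qquad \e_x(s):=[s]_\lambda(x)\in\mu\qquad(s\in V,\ x\in X_\lambda).$$

The \emph{house} of an algebraic number is the maximum of the absolute values of its complex conjugates.
We say that $a\in R$ is \emph{bounded on $X_\lambda$} if there is an integer $M\ge1$ such that the numbers $Ma(x)$, $x\in X_\lambda$, are algebraic integers of bounded house.
Let $\mathbb T\subset\I$ be the ring generated by the coefficients of the polynomials $\det(X-\rho(\Frob_v))$, $v\notin S$.
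If $\lambda$ is arithmetic, every element of $\mathbb T$ is bounded on $X_\lambda$, by (Int) and (Pur).

\subsection{Exponential polynomials}
For a subring $A\subset\bQp$ put
$$A[V]_\lambda:=\bigoplus_{s\in V}A\,[s]_\lambda.$$
The ring $\bQp[V]=\bQp[V]_\lambda$ does not depend on $\lambda$, and we denote its fraction field by $\E\subset\Omega$.
These rings are unions of Laurent polynomial rings. Hence $\bQp[V]$ is integrally closed, and if $A$ is integrally closed in $\bQp$, then $A[V]_\lambda$ is integrally closed in $\bQp[V]$.

\subsection{Zeros of Iwasawa functions}
We use the following result of Monsky \cite{monsky}; see also \cite{serban}.

\begin{theorem}\label{monsky}
Let $U$ be a free $\Z_p$-module of finite rank, let $\cO'$ be the ring of integers of a finite extension of $\Q_p$, and let $0\neq F\in\cO'[[U]][1/p]$.
Then there are non-zero $\tau_1,\ldots,\tau_k\in U$ such that every character $\psi$ of $U$ of finite order with $F(\psi)=0$ satisfies $\psi(\tau_j)=1$ for some $j$.
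\end{theorem}

It is enough to know this for $\cO'=\Z_p$, since $F$ divides its norm.

\section{Application of bounds for cyclotomic integers}\label{cyclotomic}

\begin{lemma}\label{short}
An element $y\in\Z[\mu]$ of house at most $B$ is a sum of at most $(p-1)B^2$ terms $\pm\xi$ with $\xi\in\mu$.
\end{lemma}
\begin{proof}
Write $y=\sum b_i\zeta^i$ with $b_i\in\Z$, where $\zeta$ has order $p^m$, $m\ge1$, and $0\le i<(p-1)p^{m-1}$.
The mean of the conjugates of $\xi\in\mu$ is $1$ if $\xi=1$, is $-1/(p-1)$ if $\xi$ has order $p$, and is $0$ otherwise.
Divide the indices into classes $C$ modulo $p^{m-1}$. Each class has $p-1$ elements, so the mean of $|\sigma(y)|^2$ over the conjugates of $y$ is
$$\sum_C\Big(\frac p{p-1}\sum_{i\in C}b_i^2-\frac1{p-1}\Big(\sum_{i\in C}b_i\Big)^2\Big)\ge\frac1{p-1}\sum_ib_i^2$$
by the Cauchy--Schwarz inequality. Hence $\sum|b_i|\le\sum b_i^2\le(p-1)B^2$.
\end{proof}

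\begin{prop}\label{key}
Let $L$ be a number field, $d\ge1$, $a\in R$, and let $Y\subset X_\lambda$ be dense. Suppose that the numbers $a(x)$, $x\in Y$, are algebraic integers of bounded house
and of degree at most $d$ over $L(\mu)$. Then $a$ is a root of a monic polynomial of degree $d$ with coefficients in $\bQ[V]_\lambda$.
If $L=\Q$, the coefficients can be taken in $\Z[\mu][V]_\lambda$.
\end{prop}
\begin{proof}
Let $Q_x$ be the minimal polynomial of $a(x)$ over $L(\mu)$, multiplied by a power of $X$ so as to have degree $d$. Its coefficients are algebraic integers of bounded house.
Choose a basis $\{f_i\}$ of $L(\mu)/\Q(\mu)$ consisting of algebraic integers, and let $\{f_i^*\}$ be the dual basis for the trace form. If $L=\Q$, take $f_1=1$.
A coefficient $y$ of $Q_x$ equals $\sum_i{\rm Tr}(yf_i)f_i^*$, and Lemma \ref{short} applies to each ${\rm Tr}(yf_i)$ with a bound independent of $x$.
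So after replacing $Y$ by a dense subset we have
\begin{equation}\label{shape}
Q_x(X)=X^d+\sum_{j=1}^Je_j\,\xi_j(x)X^{k_j},\qquad\xi_j(x)\in\mu,
\end{equation}
where $J$, the exponents $k_j<d$ and the numbers $e_j\in\{\pm f_i^*\}$ do not depend on $x\in Y$.

Put $W'=W\oplus\Z_pu_1\oplus\cdots\oplus\Z_pu_J$. For $x\in Y$ let $\psi_x$ be the character of $W'$ of finite order which equals $\e_x$ on $W$ and sends $u_j$ to $\xi_j(x)$.
Replace $Y$ by a dense subset for which the rank of $\bigcap_{x\in Y}\ker\psi_x$ is as large as possible, and let $N$ be the saturation of this submodule in $W'$.
The $\psi_x$ have finitely many restrictions to $N$, so we may assume that they all have the same restriction $\theta$.
We have $N\cap W=0$. Otherwise $[s]_\lambda-1$ would vanish on $Y$ for some $s\neq0$. Write $W'=N\oplus U$.

Let $\cO'\supset\cO$ be the ring of integers of a finite extension of $\Q_p$ containing $\lambda(W)$ and the $e_j$, and put $\Lambda'=\cO'[[W]]$.
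Let $m(X)\in\Lambda'[1/p][X]$ be the minimal polynomial of $a$ over $\Frac\,\Lambda'$, and consider the resultant
$$\Delta:={\rm Res}_X\Big(m(X),\,X^d+\sum_je_j[u_j]X^{k_j}\Big)\in\cO'[[W']][1/p].$$
Extend $\lambda|_W$ to $W'$ by $\lambda(u_j)=1$. By (\ref{shape}) we have $\Delta(\lambda\psi_x)=0$ for $x\in Y$.
The function $\psi'\mapsto\Delta(\lambda\cdot(\theta\oplus\psi'))$ on characters of $U$ is given by an element of $\cO''[[U]][1/p]$, where $\cO''$ is finite over $\cO'$.
If this element were non-zero, Theorem \ref{monsky} would give a non-zero $\tau\in U$ with $\psi_x(\tau)=1$ on a dense subset of $Y$. This contradicts the maximality of the rank. Hence
\begin{equation}\label{flat}
\Delta(\lambda\psi)=0\quad\text{for every $\psi$ of finite order with $\psi|_N=\theta$.}
\end{equation}

Since $N\cap W=0$, there is a $\Z_p$-linear map $\pi:W'\lra V$ which is the identity on $W$ and zero on $N$. Fix $x_0\in Y$. For any $x\in X_\lambda$, the character
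$$\psi=\psi_{x_0}\cdot\big((\e_x/\e_{x_0})\circ\pi\big)$$
has finite order, equals $\theta$ on $N$, and equals $\e_x$ on $W$. It sends $u_j$ to $\theta_j\e_x(s_j)$, where $s_j=\pi(u_j)$ and $\theta_j\in\mu$ do not depend on $x$. Put
$$Q(X):=X^d+\sum_je_j\theta_j[s_j]_\lambda X^{k_j}.$$
By (\ref{flat}), the element ${\rm Res}_X(m,Q)$ of $R$ vanishes on $X_\lambda$, so it is zero. Thus $Q$ has a root which is conjugate to $a$ over $\Frac\,\Lambda'$.
In other words, $a$ is a root of $\gamma(Q)$ for some automorphism $\gamma$ of $\Omega$ over $\Frac\,\Lambda'$.
Now $\gamma$ fixes $e_j$. It multiplies $\theta_j[s_j]_\lambda$ by an element of $\mu$, because $(\theta_j[s_j]_\lambda)^{p^b}\in\Lambda'$ for large $b$. So $\gamma(Q)$ has the required form.
\end{proof}

\section{Minimal polynomials of Hecke operators}\label{minimal}

From here until the end of Section \ref{proof} we assume the hypotheses of Theorem \ref{main}, and $d$ denotes a bound for $[\Q(x)(\mu):\Q(\mu)]$ on a dense subset of $X_{\lambda_0}$.
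We extend $\lambda_0$ and the $\chi_i$ to $V$ once and for all. This also extends the weights $\lambda_0\chi_i^m$.

By Proposition \ref{key}, every $a\in\mathbb T$ is integral over $\bQp[V]$ and has degree at most $d$ over $\E$.

\begin{defin}
Let $a\in R$ be integral over $\bQp[V]$, of degree $D$ over $\E$. We write its minimal polynomial over $\E$ as
\begin{equation}\label{minpoly}
P_a(X)=X^D+\sum_{k<D}\sum_{s\in V}c^\lambda_{k,s}(a)\,[s]_\lambda X^k .
\end{equation}
The \emph{support} of $a$ is the finite set of $s\in V$ such that $c^\lambda_{k,s}(a)\ne0$ for some $k$.
\end{defin}

Neither $P_a$ nor the support depends on $\lambda$. The coefficients for different weights are related by
\begin{equation}\label{change}
c^{\lambda\chi}_{k,s}(a)=\chi(s)\,c^\lambda_{k,s}(a).
\end{equation}
This is how information passes from one weight to another. Evaluating $P_a(a)=0$ at a point gives
\begin{equation}\label{system}
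a(x)^D+\sum_{k,s}c^\lambda_{k,s}(a)\,\e_x(s)\,a(x)^k=0\qquad(x\in X_\lambda).
\end{equation}

\begin{lemma}\label{algebraic}
If $a(x)\in\bQ$ for all $x\in X_\lambda$, then all $c^\lambda_{k,s}(a)$ lie in $\bQ$.
\end{lemma}
\begin{proof}
The finitely many elements $[s]_\lambda a^k$, with $k<D$ and $s$ in the support, are linearly independent over $\bQp$. As $X_\lambda$ is dense, they are independent as functions on $X_\lambda$.
So the $c^\lambda_{k,s}(a)$ form the unique solution of the linear system (\ref{system}), whose coefficients are algebraic.
\end{proof}

Put $a_v:=\tr\,\rho(\Frob_v)$, and let $\bZ$ be the ring of algebraic integers.

\begin{prop}\label{weil}
Let $v\notin S$ have residue characteristic $\ell$, let $s$ be in the support of $a_v$, and let $1\le i\le t$. Then $\chi_i(s)$ is a unit of $\bZ[1/\ell]$, and there is $j\in\Z$ such that
$$\chi_i(s)\,\sigma(\chi_i(s))=\ell^{\,j}$$
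for every complex conjugation $\sigma\in G_\Q$.
\end{prop}
\begin{proof}
Write $a=a_v$, and let $\lambda$ be an arithmetic weight. By Lemma \ref{algebraic} and (\ref{system}), the degree of $a(x)$ over $\Q(\mu)$ is bounded on $X_\lambda$.
Apply Proposition \ref{key} with $L=\Q$ to $\ell^ha$, where $h$ is as in (Int). It shows that $a$ is integral over $\bZ[1/\ell][V]_\lambda$.
The same is then true of the conjugates of $a$ over $\E$, and of the coefficients of $P_a$. Therefore $c^\lambda_{k,s}(a)\in\bZ[1/\ell]$.

Fix $k$ with $c:=c^{\lambda_0}_{k,s}(a)\ne0$. Taking $\lambda=\lambda_0\chi_i^m$ and using (\ref{change}), we get $c\,\chi_i(s)^m\in\bZ[1/\ell]$ for all $m\ge0$. Hence
\begin{equation}\label{integral}
\chi_i(s)\in\bZ[1/\ell].
\end{equation}

Now put $a^*=\tr\,\rho(\Frob_v^{-1})$, and let $\sigma$ be a complex conjugation. For $x\in X_\lambda$ we have $\sigma(a(x))=(Nv)^{w_\lambda}a^*(x)$ by (Pur), and $\sigma(\e_x(s'))=\e_x(-s')$ for $s'\in V$.
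Apply $\sigma$ to (\ref{system}). Since $X_\lambda$ is dense, $a^*$ is a root of
\begin{equation}\label{dual}
X^D+\sum_{k',s'}\sigma\big(c^\lambda_{k',s'}(a)\big)\,(Nv)^{w_\lambda(k'-D)}\,\lambda(s')\,[-s']\,X^{k'}.
\end{equation}
So $a^*$ is integral over $\bQp[V]$, of degree $D^*\le D$. Lemma \ref{algebraic} applies to $a^*$, and the same argument with $a$ and $a^*$ interchanged gives $D\le D^*$.
Thus (\ref{dual}) is $P_{a^*}$, and it does not depend on $\lambda$. Compare the coefficients of $[-s]X^k$ for $\lambda=\lambda_0$ and $\lambda=\lambda_0\chi_i$. By (\ref{change}) we obtain
$$\chi_i(s)\,\sigma(\chi_i(s))=(Nv)^{(w_{\lambda_0\chi_i}-w_{\lambda_0})(D-k)}.$$
Together with (\ref{integral}), this also shows that $\chi_i(s)$ is a unit of $\bZ[1/\ell]$.
\end{proof}

\section{The field of definition of the minimal polynomials}\label{field}

So far the number field generated by the $c^\lambda_{k,s}(a_v)$ may depend on $v$. In this section we remove this dependence, using (Gal).
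We begin with a variant of a well-known lemma of Faltings \cite{faltings}.

\begin{lemma}\label{generate}
Let $\lambda$ be an arithmetic weight. There is a finite set $\mathcal A\subset\mathbb T$ such that $\Q(x)=\Q(a(x):a\in\mathcal A)$ for all $x\in X_\lambda$.
\end{lemma}
\begin{proof}
Let $\bar\rho$ be one of the finitely many reductions in (Gal), defined over a finite field $k$. By \cite{chenevier}, Section 3, the determinant of $\bar\rho$, on the Galois group of the
maximal extension of $K$ unramified outside $S$, has a universal deformation ring. This ring is a complete Noetherian local algebra over the Witt vectors of $k$,
and it is topologically generated by the coefficients of the universal characteristic polynomials.
By the Chebotarev density theorem and the Noetherian property, the polynomials of finitely many Frobenius elements suffice.

Choose a finite set $\Sigma$ of places outside $S$ which has this property for each $\bar\rho$, and whose Frobenius polynomials distinguish the different $\bar\rho$.
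Two of the representations $\rho_{x,\sigma}$ with the same Frobenius polynomials at $\Sigma$ then have the same Frobenius polynomials at all $v\notin S$.
Apply this to $\rho_{x,\sigma}$ and $\rho_{x,1}$. If $\sigma$ fixes $H_{v,x}$ for $v\in\Sigma$, it fixes $\Q(x)$.
So we may take for $\mathcal A$ the set of coefficients of $\det(X-\rho(\Frob_v))$, $v\in\Sigma$.
\end{proof}

\begin{lemma}\label{tower}
Let $\lambda$ be an arithmetic weight. There is a number field $L$ such that $c^\lambda_{k,s}(a)\in L(\mu)$ for all $a\in\mathbb T$ and all $k,s$.
\end{lemma}
\begin{proof}
Let $\mathcal A$ be as in Lemma \ref{generate}. Choose an integral linear combination $b$ of its elements with $\E(b)=\E(\mathcal A)$, and put $\delta=[\E(b):\E]$.
Each $a'\in\mathcal A$ satisfies a relation
\begin{equation}\label{primitive}
q\,a'=\sum_{k<\delta}q_k\,b^k,\qquad q,q_k\in\bQp[V],\quad q\ne0.
\end{equation}
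This is a linear relation among finitely many elements $[s]_\lambda a'$ and $[s]_\lambda b^k$, all of which take algebraic values on $X_\lambda$.
The space of such relations is therefore defined over $\bQ$, and we may assume that $q,q_k\in\bQ[V]_\lambda$.
Let $L$ be a number field containing the coefficients of these $q$ and $q_k$, for all $a'\in\mathcal A$, and the numbers $c^\lambda_{k,s}(b)$. We note three facts about $x\in X_\lambda$.
\begin{enumerate}[(i)]
\item The degree of $b(x)$ over $L(\mu)$ is at most $\delta$, by (\ref{system}).
\item Outside a non-dense set we have $\Q(x)\subset L(\mu)(b(x))$, by (\ref{primitive}) and Lemma \ref{generate}.
\item Let $L'$ be a finite extension of $L$. Outside a non-dense set depending on $L'$, the degree of $b(x)$ over $L'(\mu)$ equals $\delta$.
Otherwise Proposition \ref{key}, applied to an integral multiple of $b$, would give $[\E(b):\E]\le\delta-1$.
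\end{enumerate}

Now fix $a\in\mathbb T$, of degree $D$ over $\E$, and let $L_0$ be the number field generated over $L$ by the $c^\lambda_{k,s}(a)$.
Let $f_1,\ldots,f_N$ be the elements $[s]_\lambda a^k$ with $k<D$ and $s$ in the support of $a$. We choose $x_1,\ldots,x_N\in X_\lambda$ successively so that $x_j$ satisfies the inclusion in (ii),
satisfies the equality in (iii) for $L'=L_0(b(x_1),\ldots,b(x_{j-1}))$, and
$$\det\big(f_u(x_{u'})\big)_{1\le u,u'\le j}\ne0.$$
This is possible. As a function of $x_j$ the determinant is a non-trivial linear combination of $f_1,\ldots,f_j$, so each of the three conditions excludes only a non-dense set.

Put $M=L(\mu)(b(x_1),\ldots,b(x_N))$. By (ii) and Cramer's rule applied to (\ref{system}), the $c^\lambda_{k,s}(a)$ lie in $M$.
By (i) we have $[M:L(\mu)]\le\delta^N$, and by (iii) we have $[ML_0:L_0(\mu)]=\delta^N$. Hence $M$ and $L_0(\mu)$ are linearly disjoint over $L(\mu)$, and
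$c^\lambda_{k,s}(a)\in M\cap L_0(\mu)=L(\mu)$.
\end{proof}

\begin{prop}\label{fixed}
Let $\lambda$ be an arithmetic weight. There is a number field $E_\lambda$ such that $c^\lambda_{k,s}(a)\in\mu\cdot E_\lambda$ for all $a\in\mathbb T$ and all $k,s$.
\end{prop}
\begin{proof}
We may assume that the field $L$ of Lemma \ref{tower} is Galois over $\Q$.
The field $\mathcal F$ generated by $\I$ and $\lambda(W)$ is finite over $\Frac\,\Lambda$, so $\mathcal F(\mu)/\mathcal F$ is infinite.
Hence there is an automorphism $\gamma$ of $\Omega$ over $\mathcal F$ which acts on $\mu$ by $\xi\mapsto\xi^u$, with $u\in\Z_p^\times$ of infinite order.
It generates an open subgroup of $\Gal(L(\mu)/\Q)$ topologically, so its fixed field $E_\lambda$ in $L(\mu)$ is a number field.

The automorphism $\gamma$ preserves $\bQp$. Since $[s]_\lambda^{p^b}\in\mathcal F$ for large $b$, it multiplies each $[s]_\lambda$ by an element of $\mu$.
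So $\gamma$ preserves $\E$, and as it fixes $a$, it fixes $P_a$. Let $c=c^\lambda_{k,s}(a)\ne0$. By (\ref{minpoly}) we get $\gamma(c)/c\in\mu$.
The map $\xi\mapsto\gamma(\xi)/\xi=\xi^{u-1}$ is surjective on $\mu$. Thus $c/\xi$ is fixed by $\gamma$ for some $\xi\in\mu$, and $c/\xi\in E_\lambda$ by Lemma \ref{tower}.
\end{proof}

\section{Proof of the Main Theorem}\label{proof}

Let $E_1$ be a finite Galois extension of $\Q$ containing $E_{\lambda_0}$ and all $E_{\lambda_0\chi_i}$.
Let $E$ be the subfield generated by those $\alpha\in E_1^\times$ for which $\alpha\sigma(\alpha)$ is a rational number independent of the complex conjugation $\sigma$.
Then $E$ is Galois over $\Q$ and all complex conjugations agree on it. So $E$ is totally real or CM. We write $\bar\alpha$ for the complex conjugate of $\alpha\in E$,
and $e$ for the number of roots of unity in $E$.

Let $s$ be in the support of $a_v$. By (\ref{change}) and Propositions \ref{weil} and \ref{fixed}, for each $i$ we can write
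\begin{equation}\label{alpha}
\chi_i(s)=\xi\alpha,\qquad\xi\in\mu,\quad\alpha\in\cO_E[1/\ell]^\times,\quad\alpha\bar\alpha=\ell^{\,j}.
\end{equation}

The $\chi_i$ take values in the principal units of $\bQp$, and the map $s\mapsto(\log\chi_i(s))_i$ is $\Q_p$-linear on $V$. It is injective because the $\chi_i$ have no common kernel in $W$. Hence the sets
$$B_m:=\{s\in V\ :\ |2e\log\chi_i(s)|_p\le p^{-m}\text{ for all }i\}$$
form a basis of neighborhoods of $0$ in $V$. Let $E(m)\subset E^{\rm ab}$ be the compositum of $\Q(\mu_{p^m})$ and the ray class field of $E$ modulo $p^m$. It is Galois over $\Q$.

\begin{lemma}\label{small}
Let $m\ge2$ and $v\notin S$. If the rational prime $\ell$ below $v$ splits completely in $E(m)$, then the support of $a_v$ is contained in $B_m$.
\end{lemma}
\begin{proof}
We have $\ell\equiv1\bmod p^m$, and every prime of $E$ above $\ell$ has a generator which is congruent to $1$ modulo $p^m$.
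So the number $\alpha$ in (\ref{alpha}) can be written as $\eta\beta$, with $\eta\in\cO_E^\times$ and $\beta\equiv1\bmod p^m$.
By Kronecker's theorem $\eta/\bar\eta$ is a root of unity. Therefore
$$\alpha^{2e}=\ell^{\,je}(\alpha/\bar\alpha)^e=\ell^{\,je}(\beta/\bar\beta)^e\equiv1\bmod p^m.$$
It follows that $|2e\log\chi_i(s)|_p=|\log\alpha^{2e}|_p\le p^{-m}$.
\end{proof}

Put $H=\Gal(\bQ/KE^{\rm ab})$, a normal subgroup of $G_K$, and let $g\in H$. We claim that $\tr\,\rho(g)$ takes at most $d$ values on $X_{\lambda_0}$.
Suppose that its values at $x_0,\ldots,x_d\in X_{\lambda_0}$ are distinct. Choose $m\ge 2$ so large that $\e_{x_0},\ldots,\e_{x_d}$ are trivial on $B_m$.
The element $g$ fixes $E(m)$, and the functions $g'\mapsto(\tr\,\rho(g'))(x_j)$ are continuous.
By the Chebotarev density theorem there is a place $v\notin S$ of degree one, above a prime $\ell$ unramified in $E(m)$, such that $\Frob_v$ fixes $E(m)$
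and $a_v(x_0),\ldots,a_v(x_d)$ are distinct. Then $\ell$ splits completely in $E(m)$. By Lemma \ref{small} and (\ref{system}), these $d+1$ numbers are roots of the single polynomial
$$X^D+\sum_{k,s}c^{\lambda_0}_{k,s}(a_v)X^k,$$
whose degree $D$ is at most $d$. This is a contradiction, and the claim follows.

If $c_1,\ldots,c_{d'}$ are the values taken, then $\prod_j(\tr\,\rho(g)-c_j)$ vanishes on the dense set $X_{\lambda_0}$. So it is zero, and $\tr\,\rho(g)$ is constant. This proves the first assertion.

For (a) and (b), let $A\subset M_n(\Omega)$ be the $\Omega$-span of $\rho(H)$. By Clifford's theorem $\rho|_H$ is semisimple, so the trace form on $A$ is non-degenerate.
Choose a basis of $A$ inside $\rho(H)$. Since all traces on $\rho(H)$ are constant, every element of $\rho(H)$ has constant coordinates in this basis.
For $g\in G_K$, conjugation by $\rho(g)$ preserves $\rho(H)$. Hence
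\begin{equation}\label{adjoint}
\text{all eigenvalues of ${\rm Ad}\,\rho(g)$ on $A$ are constant.}
\end{equation}
Let $\mathbf G$ be the identity component of the Zariski closure of $\rho(G_K)$. It is reductive. The group $H$ contains the commutators of $G_{KE}$,
so the Zariski closure of $\rho(H)$ contains the derived group $\mathbf G^{\rm der}$. In particular $\mathbf G^{\rm der}\subset A$.

Case (a): The given element $\rho(g)$ has distinct eigenvalues, and we may assume that it is diagonal. By (\ref{adjoint}) and the hypothesis, $A$ consists of diagonal matrices.
So $\mathbf G^{\rm der}$ is trivial, and $\rho$ has abelian image on a subgroup of finite index.
The kernel of $\rho$ is closed, since it consists of the $g_1$ with $\tr\,\rho(g_1g_2)=\tr\,\rho(g_2)$ for all $g_2$. Hence $\rho$ also has abelian image on the closure of that subgroup, which is open.

Case (b): The group $\mathbf G^{\rm der}$ acts irreducibly, so $A=M_n(\Omega)$, and (\ref{adjoint}) is the assertion. This finishes the proof of Theorem \ref{main}. \qed

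\section{Hida families for definite unitary groups}\label{unitary}

We work in the setting of Geraghty \cite{geraghty}, Section 2. Let $K$ be a CM field which is unramified over its maximal totally real subfield $K^+$ at all finite places.
Let $p$ be odd, and suppose that the places of $K^+$ above $p$ split in $K$. Let $G/K^+$ be the unitary group of a totally definite hermitian space of dimension $n\ge2$ over $K$,
quasi-split at all finite places. Fix a sufficiently small tame level which is hyperspecial at the inert places.
Let $W$ be a torsion-free open pro-$p$ subgroup of the diagonal torus of $GL_n(\cO_{K^+}\otimes\Z_p)$. It acts on ordinary forms through the diamond operators.

Let $\I$ be the quotient by a minimal prime of the ordinary Hecke algebra, localized at a non-Eisenstein maximal ideal.
We use the following facts from \cite{geraghty}, Sections 2 and 3, together with base change \cite{labesse}.
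\begin{enumerate}
\item[(H1)] The domain $\I$ contains $\Lambda=\cO[[W]]$ and is finite over it. There is a continuous representation $\rho:G_K\lra GL_n(\I)$, unramified outside a finite set $S$,
whose reduction is absolutely irreducible.
\item[(H2)] Each dominant weight $\lambda$ determines an algebraic character of $W$, again denoted by $\lambda$. Sums of weights give products of characters, and these characters have no common kernel.
For $x\in X_\lambda(\I)$, the specialization $\rho_x$ is the Galois representation of a regular algebraic, conjugate self-dual, cuspidal representation $\pi_x$ of $GL_n(\A_K)$
of weight $\lambda$. The level of $\pi_x$ away from $p$ is bounded independently of $x$.
\item[(H3)] For $g$ in an inertia group above $p$ which corresponds to a local unit $u$ close to $1$, the eigenvalues of $\rho(g)$ are constant multiples of $[s_1],\ldots,[s_n]$.
Here $s_j\in W$ is the diagonal matrix with $u^{\pm1}$ in the $j$-th place and $1$ elsewhere, the sign depending on normalizations.
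\end{enumerate}

\begin{lemma}\label{verify}
The family $\rho$ is arithmetic at every dominant weight.
\end{lemma}
\begin{proof}
Take for $\chi_1,\ldots,\chi_t$ a set of generators of the monoid of dominant weights. By (H2) it is enough to show that every dominant $\lambda$ is an arithmetic weight.

Let $x\in X_\lambda(\I)$. By \cite{clozel1}, Th\'eor\`eme 3.13, the Hecke eigenvalues of $\pi_x$ are algebraic, and their conjugates under any $\sigma\in G_\Q$ belong to a
regular algebraic cuspidal representation of the same level. This representation is again conjugate self-dual, so it has a $p$-adic Galois representation, unramified outside $S$ \cite{CH}.
This gives (Rat) and the first part of (Gal). Condition (Pur) holds by \cite{clozel2}.

All these representations occur in the Betti cohomology of the locally symmetric spaces of $GL_n/K$ with algebraic coefficients \cite{clozel1}.
After multiplication by a power of $\ell$ which depends only on $v$ and $\lambda$, the Hecke operators at $v$ preserve the cohomology with coefficients in a lattice. This gives (Int).

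Finally, fix a pro-$p$ level subgroup at $p$. A finite-dimensional smooth representation of it over $\overline{\F}_p$ is a successive extension of trivial representations.
By Shapiro's lemma and the long exact sequence, a system of eigenvalues modulo $p$ of the given tame level, of any weight and any level at $p$,
therefore occurs in the cohomology of this fixed level with coefficients in $\overline{\F}_p$ (cf. \cite{AS}). That cohomology is finite dimensional, which gives the second part of (Gal).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-unitary}]
The implication (2)$\Rightarrow$(3) holds because $X_\lambda(\I)$ is Zariski dense.

Assume (3). By (H3) with $u\neq1$, there is an element $g$ as in Theorem \ref{main}(a). By Lemma \ref{verify}, $\rho$ has abelian image on an open normal subgroup $G'$.
As $\rho$ is irreducible over $\Omega$, its restriction to $G'$ is a sum of $n$ characters. They are distinct, since every positive power of $\rho(g)$ has distinct eigenvalues.
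By Clifford theory $\rho$ is induced from a character of the stabilizer of one of them. This is (1).

Assume (1), and let $G'$ be an open normal subgroup, of index $N$, on which $\rho$ has abelian image.
For $x\in X_\lambda(\I)$, the restriction $\rho_x|_{G'}$ is a sum of Hodge--Tate characters. There are finitely many possibilities for their labelled Hodge--Tate weights,
since those of $\rho_x$ are determined by $\lambda$ \cite{CH}, and finitely many possibilities for their reductions.
By class field theory, two such characters with the same weights and the same reduction differ by a character of finite $p$-power order.
So for each $v\notin S$ the eigenvalues of $\rho_x(\Frob_v)^N$, and hence those of $\rho_x(\Frob_v)$, lie in finitely many cosets of $\mu$ in $\bQ^\times$ as $x$ varies.
Now (2) follows from Lemma \ref{generate}, whose proof uses only (Rat) and (Gal).
\end{proof}

\begin{corollary}\label{count}
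Suppose that $\rho$ is not induced from a character. Fix a dominant weight $\lambda$ and $d\ge1$, and put $r=n[K^+:\Q]$.
There are at least $p^{mr}$ points $x\in X_\lambda(\I)$ for which $\kappa_x/\lambda$ has order at most $p^m$. Only $O(p^{m(r-1)})$ of them satisfy $[\Q(x)(\mu):\Q(\mu)]\le d$.
\end{corollary}
\begin{proof}
Above each character of $W$ there lies at least one point of $\I$, and at most a bounded number. This gives the first assertion.
By Theorem \ref{main-unitary}, a non-zero element of $\Lambda$ vanishes at all points of degree at most $d$.
Twist it by $\lambda$ and apply Theorem \ref{monsky}. For each of these points, $\kappa_x/\lambda$ is trivial on one of finitely many fixed non-zero elements $\tau\in W$.
For each $\tau$ there are $O(p^{m(r-1)})$ such characters of order at most $p^m$.
\end{proof}

\end{document}
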